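# Subgroups of Out(Fₙ) have uniform exponential growth

Claude

*Autonomous unpublished manuscript*

**Abstract.** Every finite subset of $\mathrm{Out}(F_n)$ either generates a virtually abelian group, or admits two words, of length bounded in terms of $n$ alone, that generate a free semigroup. Thus $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$ have locally uniform exponential growth. We also prove a uniform Kolchin theorem. Both results follow from a bounded-length counterpart of the subgroup decomposition theorem of Handel and Mosher.

## 1. Introduction

For a finite subset $S$ of a group, *length* means word length in $S\cup S^{-1}$.

**Theorem A.** For every $n$ there is $N=N(n)$ with the following property. If $S\subset \mathrm{Out}(F_n)$ is finite and $\langle S\rangle$ is not virtually abelian, then two elements of length at most $N$ freely generate a free semigroup. In particular, the exponential growth rate of $\langle S\rangle$ with respect to $S$ is at least $2^{1/N}$.

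The same holds for $\mathrm{Aut}(F_n)$, which embeds in $\mathrm{Out}(F_{n+1})$.

**Theorem B.** For every $n$ there is $N=N(n)$ such that, if $S\subset\mathrm{Out}(F_n)$ is finite and $\langle S\rangle$ contains an exponentially growing outer automorphism, then it contains one of length at most $N$.

**Previous results.** Uniform growth theorems are known for linear groups (Eskin–Mozes–Oh [EMO], Breuillard [Br]) and for subgroups of mapping class groups (Mangahas [Ma]). Anderson, Aramayona and Shackleton [AAS] showed that the whole group $\mathrm{Out}(F_n)$ has uniform exponential growth. Their argument uses the map to $\mathrm{GL}_n(\mathbb Z)$ and says nothing about subgroups of its kernel.

Clay and Pettet [CP1] raised the problem of proving Mangahas' theorem for $\mathrm{Out}(F_n)$. Bering [Be] proved that uniform powers of two *linearly growing* outer automorphisms generate a free or an abelian group. Kropholler, Lyman and Ng [KLN] proved locally uniform exponential growth for free-by-cyclic groups and for automorphism groups of *one-ended* torsion-free hyperbolic groups, leaving $\mathrm{Out}(F_n)$ and $\mathrm{Aut}(F_n)$ open. Theorem A settles both cases. The Tits alternative and the Kolchin theorem of Bestvina, Feighn and Handel [BFH1, BFH2] give no bounds on word length.

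**Method.** Handel and Mosher [HM1] work in
$$\mathrm{IA}=\ker\big(\mathrm{Out}(F_n)\to \mathrm{GL}_n(\mathbb Z/3)\big),$$
where periodic objects are fixed, and relative to a maximal invariant free factor system $\mathcal F$. A Kolchin theorem first produces one element that grows relative to $\mathcal F$. Products of powers of its conjugates then drive a free factor support up a chain of bounded length. We follow this plan, but their exponents depend on the subgroup, so we replace their limiting arguments by counting arguments. This gives the following theorem; the terms are defined in §2.

**Theorem C.** For all $n,m,D$ there is $N$ with the following property. Let $S\subset \mathrm{IA}$ have at most $m$ elements. Let $\mathcal F$ be a maximal proper $\langle S\rangle$-invariant free factor system, and suppose it is nonsporadic. Then every vertex of the relative free splitting graph $\mathcal{FS}(\mathcal F)$ is moved a distance greater than $D$ by some element of length at most $N$. Consequently, some element of length bounded in terms of $n$ and $m$ is loxodromic on $\mathcal{FS}(\mathcal F)$.

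We do not obtain free *subgroups* of bounded length [KLN, Question 1.3], nor fully irreducible elements of bounded length.

## 2. Background

Let $F=F_n$ with $n\ge2$. Constants depending on $n$ are taken nondecreasing in $n$.

A *free factor system* is a set $\{[A_1],\dots,[A_k]\}$ of conjugacy classes of nontrivial subgroups with $F=A_1*\dots*A_k*B$. It is *proper* if it is not $\{[F]\}$. These systems are ordered by inclusion up to conjugacy. Any family of them has a meet, and strictly increasing chains have at most $2n$ terms. Every collection of subgroups or lines has a *support*, the smallest system carrying it [BFH1, §2.6]. If an element of $\mathrm{IA}$ preserves the class of a free factor $A$, its restriction lies in the corresponding subgroup of $\mathrm{Out}(A)$.

A *splitting* is a minimal action of $F$ on a simplicial tree $T$, not a point, with trivial edge stabilizers. Edges have length 1, and vertices of valence 2 are allowed. We write $\mathrm{vol}(T)$ for the number of edge orbits and $\|c\|_T$ for translation length. Vertices of valence at least 3 are *natural*. They cut $T$ into at most $3n$ orbits of segments.

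Each edge of a splitting partitions $\partial F$ into two clopen sets. Two distinct points of $\partial F$ are separated by no edge exactly when they lie in the boundary of one vertex group.

A free factor system is *sporadic* if it is the system of vertex groups of a splitting with one edge orbit. It then determines that splitting.

Fix a proper system $\mathcal F$. Subgroups conjugate into its members are *peripheral*. A splitting is *relative* if peripheral subgroups are elliptic. It is a *Grushko tree* if, in addition, all vertex groups are peripheral. In a Grushko tree, the vertices with nontrivial stabilizer are called *peripheral*. The ends of any Grushko tree are identified with the points of $\partial F$ that lie in the boundary of no peripheral subgroup.

The vertices of $\mathcal{FS}(\mathcal F)$ are the relative splittings up to subdivision. Two are adjacent if one collapses onto the other. Every relative splitting is a collapse of a Grushko tree.

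If $s\in\mathrm{Out}(F)$ fixes a splitting, each lift $\Psi\in\mathrm{Aut}(F)$ of $s$ acts on it, with $\Psi(gx)=\Psi(g)\Psi(x)$. Call $s\in \mathrm{IA}$ **static** if it fixes a Grushko tree.

We use the following known results.

**(Q1)** An element of $\mathrm{IA}$ fixes each of its attracting laminations. It fixes every periodic free factor system, componentwise [HM1, Theorem B]. It fixes every periodic splitting $T$ and acts trivially on the graph $T/F$ [HW, Lemma 2.6]. In particular, it fixes all collapses and subdivisions of $T$.

**(Q2)** (a) Suppose $s\in\mathrm{IA}$ preserves $\mathcal F$, and $\mathcal F$ carries all its attracting laminations. Then there is an $s$-invariant chain $\mathcal F=\mathcal F_0\sqsubset\dots\sqsubset\mathcal F_k=\{[F]\}$ of one-edge extensions. That is, each step adds a cyclic component, replaces $A_1,A_2$ by $A_1*A_2$, or replaces $A_1$ by $A_1*\mathbb Z$ [HM1, Theorem E].

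(b) If $\mathcal F$ is a nonsporadic maximal proper invariant system for a finitely generated $\Gamma\le\mathrm{IA}$, then $\Gamma$ contains an element that is fully irreducible relative to $\mathcal F$ [HM1, Theorem C].

**(Q3)** The graph $\mathcal{FS}(\mathcal F)$ is $\delta(n)$-hyperbolic. There is $\tau(n)>0$ such that every element of $\mathrm{Out}(F)$ having an attracting lamination with support $\{[F]\}$ has stable translation length at least $\tau(n)$ on $\mathcal{FS}(\emptyset)$ [HM3, Part I, and Theorem A of Parts II–III].

**(Q4)** If Grushko trees satisfy $\|\cdot\|_{X'}\le L\|\cdot\|_X$, there is an equivariant $L$-Lipschitz map $X\to X'$ [FM]. It is onto by minimality, so $\mathrm{vol}(X')\le L\,\mathrm{vol}(X)$.

**(Q5)** For every $\delta$ there is $D_0$ with the following property. Let $\Sigma$ be a finite set of isometries of a geodesic $\delta$-hyperbolic space, with $\max_{g\in\Sigma}d(x,gx)>D_0$ for all $x$. Then some element of $\Sigma$-length at most 2 is loxodromic. Moreover, either $\langle\Sigma\rangle$ preserves a pair of boundary points, or two elements of universally bounded $\Sigma$-length freely generate a free semigroup. This is Theorem 1.4 of [BF] together with the ping-pong lemma of that paper.

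**(Q6)** Virtually solvable subgroups of $\mathrm{IA}$ are abelian [BFH3, HM2].

**(Q7)** For nonsporadic $\mathcal F$, the relative free factor graph $\mathcal{FF}(\mathcal F)$ is a hyperbolic graph obtained from $\mathcal{FS}(\mathcal F)$ by equivariantly adding edges. Relatively fully irreducible elements are loxodromic on it. A group with a finite orbit in $\partial\mathcal{FF}(\mathcal F)$ virtually fixes the homothety class of a relatively arational tree [GH]. A subgroup of $\mathrm{IA}$ that preserves $\mathcal F$, fixes such a class, and has abelian image in $\mathrm{Out}(A)$ for every $[A]\in\mathcal F$, is abelian [Gu, Proposition 4.1].

**(Q8)** The sphere complex, whose simplices are the splittings of $F$, has dimension $3n-4$. The fixed set in it of any subgroup of $\mathrm{Out}(F)$ is empty or contractible [HOP].

## 3. A uniform cancellation lemma

A *morphism* $f:Y\to X$ of splittings is an equivariant simplicial map that collapses no edge. A *turn* is an ordered pair of oriented edges with the same initial vertex. It is *degenerate* if the two edges are equal, and *illegal* if it is nondegenerate but its image is degenerate.

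We need the following standard form of bounded cancellation.

**Lemma 3.1.** If a segment $[y,z]$ lies in an invariant subforest of $Y$ with $V$ edge orbits, then $f([y,z])$ lies within distance $V$ of $[f(y),f(z)]$.

*Proof.* Consider the component containing $[y,z]$, with the action of its stabilizer. On it, $f$ factors as at most $V$ equivariant Stallings folds followed by an embedding. Since $X$ has trivial edge stabilizers, each fold identifies the edges of two different orbits in adjacent pairs. So each fold maps a segment into the 1-neighbourhood of the segment joining the images of its endpoints. These bounds add under composition. ∎

**Lemma 3.2.** Let $s$ be static and let $X$ be a Grushko tree. There are an $s$-fixed Grushko tree $Y$ and a morphism $f:Y\to X$ such that:

1. no $F$-orbit of illegal turns is periodic under $s$;
2. illegal turns occur only at peripheral vertices, and their two edges lie in different $F$-orbits;
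3. there are at most $C_0=(6n)^2$ orbits of illegal turns.

We call such a morphism an *$s$-resolution* of $X$.

*Proof.* After subdivision, any $s$-fixed Grushko tree $Y$ has an equivariant simplicial map $f$ to $X$, possibly collapsing edges. Choose such a pair with $\mathrm{vol}(Y)$ minimal. If $f$ collapsed an edge, collapsing its orbit would give a smaller pair, by (Q1). So $f$ is a morphism.

Suppose an orbit of illegal turns is periodic. Fold it and pass to the minimal subtree. The result is a Grushko tree of smaller volume that maps to $X$. It is fixed by a power of $s$, hence by $s$, by (Q1). This contradiction proves (1).

At a vertex with trivial stabilizer, the orbit of a turn is determined by its image in $Y/F$. So it is fixed by $s$, and is not illegal. Two distinct edges in one orbit have distinct images, because $X$ has trivial edge stabilizers. This proves (2).

For the same reason, each pair of orbits of oriented edges contains at most one orbit of illegal turns. At most $6n$ orbits of oriented edges issue from peripheral vertices, which gives (3). ∎

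The next lemma says that boundedly many turns control whether a given edge of a path is cancelled. The bound does not depend on the volume.

Let $f:Y\to X$ be a morphism. Mark an invariant set of vertices of $Y$ containing the natural ones. The marked vertices cut $Y$ into *arcs*. Assume that $f$ is injective on each arc, and that there are at most $q$ orbits of arcs, called *types*.

Let $(a_i)$ be a sequence of arcs indexed by an interval of integers. Let $W(i)$ consist of $i$ and, for each type, the nearest index of that type on each side of $i$, when there is one. Write $W^r(i)$ for the result of iterating this operation $r$ times. Then $W(i)$ contains the neighbours of $i$, and
$$|W^r(i)|\le(2q+1)^r .$$
These sets depend only on the sequence of types.

An arc $a_i$ *survives* in a path $\alpha$ if $f\circ\alpha$ crosses each edge of $f(a_i)$ exactly once.

**Lemma 3.3.** Put $r=q(q+2)$. Let $\alpha$ be a reduced concatenation of arcs $(a_j)$. If $\alpha$ makes no illegal turn at an endpoint of any $a_j$ with $j\in W^r(i)$, then $a_i$ survives in $\alpha$.

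*Proof.* Order the types by length, $\ell_1\le\ell_2\le\cdots$. We prove by induction on $t$ that the lemma holds, with $r=t(q+2)$, for paths using only the first $t$ types. The case $t=0$ is empty.

Cut $\alpha$ into *blocks*: single arcs of type $t$, and maximal subpaths containing no such arc. Let $\beta$ be the subpath running from the $(q+1)$st arc of type $t$ before $a_i$ to the $(q+1)$st such arc after it, inclusive. On a side where there are fewer such arcs, $\beta$ runs to the end of $\alpha$.

Every arc adjacent to a junction of two blocks of $\beta$ has index in $W^{q+2}(i)$. So by induction each of these arcs survives in its own block, as does $a_i$. Moreover, no junction turn is illegal.

Let $y$ be a junction. The images of the two blocks meeting at $y$ leave $f(y)$ by different edges, and neither recrosses that edge. So they lie in different directions at $f(y)$. It follows that the images of the junctions occur in order along a geodesic, and that the images of different blocks of $\beta$ share no edge. Hence $a_i$ survives in $\beta$. Also, if $\alpha$ continues past an endpoint $y$ of $\beta$, then
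$$d(f(y),f(a_i))\ge(q+1)\ell_t .$$

Suppose that the image of the part of $\alpha$ beyond $y$ meets $f(a_i)$. Then $f(z_0)=f(z)$ for some $z_0\in a_i$ and some $z$ beyond $y$. Apply Lemma 3.1 to $[z_0,z]$ and the forest of arcs of the first $t$ types. It gives $d(f(y),f(z_0))\le q\ell_t$, a contradiction. ∎

**Corollary 3.4.** There is an integer $C_1=C_1(n)$ such that the following hold for every $s$-resolution $f:Y\to X$ and every lift $\Psi$ of $s$.

1. Let $e$ be an edge of a line $\alpha\subset Y$. For all but at most $C_1$ integers $k$, the path $f(\Psi^k\alpha)$ crosses $f(\Psi^ke)$ exactly once.
2. For every conjugacy class $c$ we have $\|s^kc\|_X\le\|c\|_Y$ for all $k$, and
$$\sum_{k\in\mathbb Z}\big(\|c\|_Y-\|s^kc\|_X\big)\le C_1\|c\|_Y .$$

*Proof.* Mark the natural vertices. The lines $\Psi^k\alpha$ all have the same sequence of types. By Lemma 3.3, there is a bounded set of turns of $\alpha$ such that the conclusion of (1) holds unless $\Psi^k$ makes one of them illegal. By Lemma 3.2, each turn is made illegal by at most $C_0$ values of $k$. This proves (1).

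The first inequality in (2) holds because $f$ is 1-Lipschitz and $s$ fixes $Y$. For the second, we may assume that $c$ is hyperbolic, with axis $\alpha$. An edge crossed exactly once by $f(\Psi^k\alpha)$ lies on the axis of $\Psi^k(c)$ in $X$. Now sum (1) over the edges in one period of $\alpha$. ∎

## 4. The Kolchin step

**Proposition 4.1.** There is $N_0=N_0(n,m)$ with the following property. If $s_1,\dots,s_m\in\mathrm{IA}$ preserve $\mathcal F$, and all words of length at most $N_0$ in them are static, then they fix a common relative splitting.

*Proof.* Extend the sequence $s_i$ periodically, and choose lifts $\Psi_i$. Starting from any Grushko tree $X_0$, choose $s_i$-resolutions
$$f_i:X_i\to X_{i-1}\qquad(i\ge1).$$
This is a version of the bouncing sequence of [BFH2]. The length functions $\|\cdot\|_i=\|\cdot\|_{X_i}$ are nondecreasing in $i$. Put $J=4C_1$.

**Step 1: choice of an interval.** Let $\Delta_i$ be the set of orbits of oriented edges issuing from peripheral vertices of $X_i$. The morphisms induce maps $\Delta_j\to\Delta_i$ for $i\le j$. Let $\nu[i,j]\le6n$ be the size of the image. It does not decrease on passing to a subinterval.

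Put $M_t=m(J+1)^t$, and start with the interval $[0,M_{6n+1}]$. Whenever the current interval, of length $M_t$, has a subinterval of length $M_{t-1}$ with larger $\nu$, pass to that subinterval. This happens at most $6n$ times.

We obtain a multiple $M$ of $m$, bounded in terms of $n$ and $m$, and an interval $[a,b]$ of length $(J+1)M$, such that
$$\nu\text{ is constant on the subintervals of }[a,b]\text{ of length at least }M.\tag{1}$$

**Step 2: random exponents.** Choose $k_{a+1},\dots,k_{a+M}$ independently and uniformly in $\{1,\dots,K\}$, and extend them $M$-periodically. Put
$$w=s_{a+1}^{k_{a+1}}\cdots s_{a+M}^{k_{a+M}} .$$
We show that, for a suitable $K=K(n,m)$ and every conjugacy class $c$,
$$\mathbb E\,\|w^{J+1}c\|_a\ge\tfrac34\|c\|_b.\tag{2}$$

We may assume that $c$ is nonperipheral. Let $\alpha_b$ be its axis in $X_b$. For $a<i\le b$ put
$$\alpha_{i-1}=f_i\circ\Psi_i^{k_i}\circ\alpha_i ,$$
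without tightening. The edges of all these paths are indexed by one set $\mathbb Z$ of *positions*. By (Q1), the projection of $\alpha_i$ to $X_i/F$ does not depend on the exponents.

Fix two consecutive positions, and let $\sigma_i$ be the turn of $\alpha_i$ between them. Say that it *folds at step $i$* if $\Psi_i^{k_i}\sigma_i$ is illegal for $f_i$.

*Claim. This has probability at most $C_0/K$.*

The event is impossible unless $\sigma_i$ is at a peripheral vertex, and its edges define distinct elements of $\Delta_i$ with the same image in $\Delta_{i-1}$. These conditions do not depend on the exponents. Assume them, and let $j\le b$ be the largest index for which $\sigma_j$ is at a peripheral vertex. Both elements of $\Delta_i$ come from $\Delta_j$, so $\nu[i-1,j]<\nu[i,j]$. By (1), $j-i<M$.

The orbit of $\sigma_j$ does not depend on the exponents. This is clear if $j=b$. Otherwise $\sigma_{j+1}$ is at a vertex with trivial stabilizer, so its orbit, and that of $\Psi_{j+1}^{k_{j+1}}\sigma_{j+1}$, is determined by its projection.

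Hence the orbit of $\sigma_i$ depends only on $k_{i+1},\dots,k_j$. Since $j-i<M$, these are independent of $k_i$. Given them, Lemma 3.2 leaves at most $C_0$ values of $k_i$ for which the turn folds. This proves the claim.

Next we record which edges remain after tightening. Let $\beta_i$ be the axis obtained by tightening the periodic path $\alpha_i$. We define sets of positions
$$\mathbb Z=I_b\supset I_{b-1}\supset\dots\supset I_a$$
so that the edges of $\alpha_i$ at the positions in $I_i$, read in order, form $\beta_i$. Given $I_i$, the edges of $\alpha_{i-1}$ at those positions form the path $f_i\Psi_i^{k_i}\beta_i$. Let $I_{i-1}$ be the set of positions at which this path crosses an edge of $\beta_{i-1}$ for the last time.

These sets have period $\|c\|_b$, and $I_a$ has $\|w^{J+1}c\|_a$ elements per period. Put $p_i=\max_x\mathbb P(x\notin I_i)$. For (2) it suffices to make $p_a\le\frac14$.

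Mark in $X_i$ the images of the natural vertices of all $X_j$ with $i\le j\le b$. The number of types of arcs is at most some $q=q(n,m)$. The map $f_i$ is injective on arcs and sends marked vertices to marked vertices. So $\alpha_i$ is a concatenation of arcs, whose positions and types do not depend on the exponents, and $I_i$ is a union of these arcs.

Let $r$ be as in Lemma 3.3 and put $Q=(2q+1)^{r+1}$. Consider the arc of $\alpha_i$ with index $l$, and form the sets $W^j(l)$ in $\alpha_i$. Suppose that:

- all arcs indexed by $W^{r+1}(l)$ belong to $I_i$;
- no turn at an endpoint of an arc indexed by $W^r(l)$ folds at step $i$.

By the first condition, $W^r(l)$ and the turns adjacent to it are the same whether computed in $\alpha_i$ or in $\beta_i$. By the second condition and Lemma 3.3, the corresponding arc survives in $\Psi_i^{k_i}\beta_i$. So its positions belong to $I_{i-1}$.

The sets $W^j(l)$ formed in $\alpha_i$ are not random. A union bound therefore gives
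$$p_{i-1}\le Qp_i+2QC_0/K .$$
Since $p_b=0$ and $b-a$ is bounded, some $K=K(n,m)$ gives $p_a\le\frac14$. This proves (2). Choose $N_0$ to be an upper bound for $MK$.

**Step 3: a common splitting.** Fix $c$. By (2), some value of $w$ satisfies $\|w^{J+1}c\|_a\ge\frac34\|c\|_b$. By hypothesis $w$ is static, so $X_a$ has a $w$-resolution $Y\to X_a$. Since $J=4C_1$, Corollary 3.4(2) gives $j\in\{1,\dots,J\}$ with $\|w^jc\|_a\ge\frac34\|c\|_Y$.

Each $f_i\Psi_i^{k_i}$ is 1-Lipschitz, so $\|w^jc\|_a\le\|c\|_{a+jM}\le\|c\|_{b-M}$. Therefore
$$\|c\|_{b-M}\ \ge\ \tfrac34\|c\|_Y\ \ge\ \tfrac34\|w^{J+1}c\|_a\ \ge\ \tfrac9{16}\|c\|_b .$$
This holds for every $c$. By (Q4), $\mathrm{vol}(X_b)<2\,\mathrm{vol}(X_{b-M})$.

All our morphisms are onto. So some edge $e$ of $X_{b-M}$ has exactly one preimage in $X_b$, and hence exactly one in each $X_i$ with $b-M\le i\le b$. In each of these trees, collapse all edges outside the orbit of that preimage. The induced maps are bijective on edges, so the resulting one-edge splittings coincide. By (Q1), this splitting is fixed by $s_i$ for $b-M<i\le b$. These include all the generators. ∎

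## 5. Elements that are not static

For a nonperipheral free factor $A$, let $\mathcal Z(A)$ be the set of vertices of $\mathcal{FS}(\mathcal F)$ in which $A$ is not elliptic. It contains all Grushko trees.

**Proposition 5.1.** There is $C_2=C_2(n)$ with the following property. Suppose that $s\in\mathrm{IA}$ preserves $\mathcal F$ and is not static. Then there are a nonperipheral free factor $A$ with $s[A]=[A]$ and a pseudometric $\rho$ on $\mathcal Z(A)$ such that:

1. $\rho(Z,Z')\le C_2$ whenever $Z,Z'\in\mathcal Z(A)$ are adjacent;
2. $\rho(Z,s^kZ)\ge|k|$ for all $Z\in\mathcal Z(A)$ and $k\in\mathbb Z$.

The construction adapts subfactor projections [BFe] and relative twisting numbers [CP2].

Suppose first that $s$ has an attracting lamination not carried by $\mathcal F$. Its support is a single $s$-invariant class $[A]$, of rank at least 2, and it is an attracting lamination of $s|_A$ with full support in $A$. For $Z\in\mathcal Z(A)$, let $Z_A$ be the minimal $A$-subtree. The map $Z\mapsto Z_A$ to the free splitting graph of $A$ is $s$-equivariant, and it sends adjacent vertices to adjacent or equal vertices. By (Q3), we may take
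$$\rho(Z,Z')=d(Z_A,Z'_A)/\tau(\operatorname{rank}A).$$

The remaining case uses the following lemma.

**Lemma 5.2.** Suppose that $s$ is as in Proposition 5.1 and that $\mathcal F$ carries all its attracting laminations. Then there are a lift $\Psi$ of $s$, two fixed points $\lambda^\pm\in\partial F$ of $\Psi$ that are distinct ends of Grushko trees, and points $\xi,\eta\in\partial F\setminus\{\lambda^\pm\}$, with the following properties. Write $\xi_j=\Psi^j\xi$.

- (a) No edge of a relative splitting separates $\eta$ from $\Psi\eta$.
- (b) Let $Z$ be a relative splitting in which some edge separates $\lambda^-$ from $\lambda^+$. Then for all but at most $4C_1$ integers $j$, some edge of $Z$ separates $\{\lambda^-,\xi_j\}$ from $\{\xi_{j+1},\lambda^+\}$.

*Proof.* Take the chain given by (Q2a). Call a component $B$ of one of its terms *tame* if it is peripheral, or cyclic, or $s|_B$ fixes a Grushko tree for $B$ and its peripheral subgroups. By hypothesis $F$ is not tame. Let $B$ be the first component in the chain that is not tame.

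Then $B$ has an $s|_B$-invariant one-edge splitting $R$ with tame vertex groups. Choose a lift $\Psi$ that preserves $B$ and fixes an edge of $R$. Let $A_1,A_2\le B$ be the stabilizers of the endpoints of this edge. Both are nontrivial and $\Psi$-invariant, and $A_1\cap A_2=1$.

**Case 1: $R/B$ is a loop, and $A_1=\langle u\rangle$ is cyclic and nonperipheral.** Then $B=\langle u,x\rangle$, with $\Psi(u)=u$ and $\Psi(x)=xu^d$. Here $d\neq0$ because $B$ is not tame, and we may assume $d>0$. Put
$$\lambda^\pm=u^{\mp\infty},\qquad \xi=x^{-1}u^\infty,\qquad\eta=xu^\infty .$$
Then $\Psi\eta=\eta$ and $\xi_j=u^{-dj}\xi$. If an edge of $Z$ separates $\lambda^-$ from $\lambda^+$, then $u$ is hyperbolic in $Z$, and (b) holds for every $j$.

**Case 2: otherwise.** Each group $A_i\rtimes\langle\Psi\rangle$ acts on a tree $T_i$, chosen as follows:

- a point, if $A_i$ is peripheral;
- a line on which $A_i$ translates and $\Psi$ acts trivially, if $A_i$ is cyclic and nonperipheral;
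- an $s|_{A_i}$-fixed Grushko tree, in all other cases.

If $R/B$ is a loop, the second option does not occur, and we take $T_2$ to be the translate of $T_1$.

Suppose that $\Psi$ fixed a point in both trees. We could then blow up the vertices of $R$ to these trees, equivariantly for $B\rtimes\langle\Psi\rangle$, attaching the chosen edge at the fixed points. This would make $B$ tame. So we may assume that $\Psi$ is hyperbolic on $T_1$, which is of the third kind.

Let $\lambda^-$ and $\lambda^+$ be the repelling and attracting ends of $\Psi$ in $T_1$. Let $\xi$ be any other end of $T_1$.

We record an observation. On any $s|_{A_i}$-fixed Grushko tree of a noncyclic $A_i$, the map $\Psi$ is elliptic if and only if it preserves a nontrivial maximal peripheral subgroup of $A_i$ or is the identity on $A_i$. Indeed, $\Psi$ acts trivially on the quotient graph. So if it fixes a vertex with trivial stabilizer, it fixes all adjacent edges. A nonempty fixed set therefore contains a peripheral vertex or is the whole tree. The converse is clear.

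Consequently $\Psi$ is hyperbolic on *every* $s|_{A_1}$-fixed Grushko tree, necessarily with the same ends $\lambda^\pm$. The observation also shows that $\Psi$ either fixes a point of $\partial A_2$ or preserves a nontrivial peripheral subgroup $P\le A_2$. Let $\eta$ be that point, or any point of $\partial P$. This gives (a), and $\eta\notin\partial A_1$.

To prove (b), refine $Z$ to a Grushko tree. Let $X$ be its minimal $A_1$-subtree, and let $f:Y\to X$ be an $s|_{A_1}$-resolution. The image of the axis of $\Psi$ in $Y$ contains the line from $\lambda^-$ to $\lambda^+$ in $X$. So some edge $e$ of this axis maps to an edge that is not collapsed in $Z$. The same is true of every $\Psi^je$, since these edges lie in one $A_1$-orbit. We may therefore assume that $e$ lies between the projections of $\xi_0$ and $\xi_1$ to the axis.

All four lines from $\{\lambda^-,\xi_0\}$ to $\{\xi_1,\lambda^+\}$ cross $e$ in the same direction. Apply Corollary 3.4(1) to each of them. For all but at most $4C_1$ values of $j$, the edge $f(\Psi^je)$ separates $\{\lambda^-,\xi_j\}$ from $\{\xi_{j+1},\lambda^+\}$. ∎

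*End of the proof of Proposition 5.1.* Let $A$ be the smallest free factor whose boundary contains $\lambda^\pm$. It is nonperipheral and $\Psi$-invariant. A relative splitting $Z$ lies in $\mathcal Z(A)$ exactly when one of its edges separates $\lambda^-$ from $\lambda^+$.

For such a $Z$, the separating edges form a line, which is bi-infinite by (b). Orient it towards $\lambda^+$. Each $\zeta\in\partial F\setminus\{\lambda^\pm\}$ projects to a vertex $p(\zeta)$ of this line. By (b), $p(\xi_j)<p(\xi_{j+1})$ with at most $4C_1$ exceptions. Hence $p(\xi_j)\to\pm\infty$ as $j\to\pm\infty$, and $p(\xi_j)=p(\eta)$ for at most $4C_1+1$ values of $j$. Define the finite sum
$$\mathrm{tw}(Z)=\sum_{j\in\mathbb Z}\big(\mathbf 1[p(\xi_j)>p(\eta)]-\mathbf 1[j\ge0]\big).$$

Suppose that $Z$ collapses onto $Z'\in\mathcal Z(A)$. Strict inequalities between projections in $Z'$ also hold in $Z$. So $|\mathrm{tw}(Z)-\mathrm{tw}(Z')|\le4C_1+1$.

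The edge partitions of $sZ$ are the $\Psi$-images of those of $Z$. By (a), comparing $\xi_j$ with $\eta$ in $sZ$ is the same as comparing $\xi_{j-1}$ with $\eta$ in $Z$. So $\mathrm{tw}(sZ)=\mathrm{tw}(Z)-1$. Take $\rho(Z,Z')=|\mathrm{tw}(Z)-\mathrm{tw}(Z')|$. ∎

## 6. Driving up supports: proof of Theorem C

Let $S$ and $\mathcal F$ be as in Theorem C, and put $\Gamma=\langle S\rangle$. The next lemma adapts the "escape from subvarieties" argument of [EMO].

**Lemma 6.1.** There is $R=R(n,m,t)$ with the following property. Let $A$ be a nonperipheral free factor, and let $\mathcal G_1,\dots,\mathcal G_t$ be proper systems containing $\mathcal F$. Then there is $h\in\Gamma$ of length at most $R$ such that no $\mathcal G_i$ carries $hA$.

*Proof.* Work in the poset of systems containing $\mathcal F$. Let $U_0$ be the set of systems contained in some $\mathcal G_i$, and put
$$U_{j+1}=U_j\cap\bigcap_{g\in S\cup S^{-1}}gU_j .$$
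Each $U_j$ is downward closed. Because meets exist, it has at most $t^{(2m+1)^j}$ maximal elements.

The *height* of a system is the length of the longest chain from $\mathcal F$ to it. Let $v_j\in\mathbb N^{2n+1}$ list the numbers of maximal elements of $U_j$ of heights $2n,\dots,0$, in that order.

Suppose $U_{j+1}\ne U_j$. Then some maximal elements of $U_j$ are removed, and each new maximal element lies strictly below a removed one. So $v_{j+1}<v_j$ lexicographically. Each $v_j$ ranges over a finite set depending only on $n,m,t,j$, and the lexicographic order is a well-order. By König's lemma, the length of such a decreasing sequence is bounded in terms of $n,m,t$. Thus $U_R=U_{R+1}$ for some $R=R(n,m,t)$.

Now $\Gamma$ permutes the finitely many maximal elements of $U_R$. By (Q1) it fixes them. They are proper, so $U_R=\{\mathcal F\}$ by maximality of $\mathcal F$. In particular, the joint support of $\mathcal F$ and $A$ is not in $U_R$. So some element of length at most $R$ moves it out of $U_0$. ∎

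*Proof of Theorem C.* The group $\Gamma$ fixes no relative splitting. Otherwise, by (Q1), it would fix a one-edge relative splitting. The vertex groups of that splitting would form $\mathcal F$ by maximality, so $\mathcal F$ would be sporadic.

By Proposition 4.1, some $s\in\Gamma$ of length at most $N_0$ is not static. Take $A$ and $\rho$ from Proposition 5.1. Every vertex of $\mathcal{FS}(\mathcal F)$ is within distance 1 of a Grushko tree. So, after increasing $D$ by 2, it suffices to move a given Grushko tree $T$. We may assume that $D$ is an integer. Put
$$L=2n(D+1)+1,\qquad R=R(n,m,2^L),$$
and fix an integer
$$K>L(2C_2D+1)(2m+1)^{RL}.$$

For each $\mathbf k\in\{1,\dots,K\}^L$, we choose elements $h_1,\dots,h_L$ of length at most $R$, in that order. Write
$$g_0=1,\qquad\gamma_j=g_{j-1}h_j,\qquad g_j=\gamma_js^{k_j},\qquad A_j=\gamma_jA .$$
At stage $j$, consider the joint supports of $\mathcal F$ with the subfamilies of $A_1,\dots,A_{j-1}$. There are at most $2^L$ of them. Apply Lemma 6.1 to the $g_{j-1}^{-1}$-translates of those that are proper. This gives $h_j$ such that none of these proper supports carries $A_j$.

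Suppose that a proper system containing $\mathcal F$ carries $A_{j_1},\dots,A_{j_t}$, where $j_1<\dots<j_t$. Adding these factors to $\mathcal F$ one at a time strictly increases the support at every step. Hence:
$$\text{in any relative splitting, at most }2n\text{ of the }A_j\text{ are elliptic.}\tag{3}$$

There are at most $(2m+1)^{RL}$ possible sequences $(h_j)$. Fix one that is chosen for a proportion at least $(2m+1)^{-RL}$ of the vectors $\mathbf k$. Using this fixed sequence, define $\gamma_j$ and $g_j$ for all $\mathbf k$. Call $\mathbf k$ *$j$-bad* if
$$\rho\big(\gamma_j^{-1}T,\ \gamma_j^{-1}g_LT\big)\le C_2D .$$
The first tree does not depend on $k_j$. The second has the form $s^{k_j}T'$, where $T'$ does not depend on $k_j$. By Proposition 5.1(2), once the other coordinates are fixed, at most $2C_2D+1$ values of $k_j$ are $j$-bad.

So the proportion of vectors that are $j$-bad for some $j$ is at most $L(2C_2D+1)/K$. By the choice of $K$, some $\mathbf k$ satisfies (3) and is $j$-bad for no $j$.

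For this $\mathbf k$, suppose that a path of length at most $D$ joins $T$ to $g_LT$. By (3) and the choice of $L$, some $A_j$ is elliptic at no vertex of the path. The $\gamma_j^{-1}$-translate of the path then lies in $\mathcal Z(A)$. By Proposition 5.1(1), $\mathbf k$ is $j$-bad, a contradiction.

Thus $d(T,g_LT)>D$, and $g_L$ has length at most $L(R+KN_0)$. The last assertion of the theorem follows from (Q3) and (Q5). ∎

## 7. Proofs of Theorems A and B

The subgroup $\langle S\rangle\cap\mathrm{IA}$ has index at most $d=|\mathrm{GL}_n(\mathbb Z/3)|$ in $\langle S\rangle$. By Schreier's lemma it is generated by elements of length at most $2d-1$. So in both theorems we may assume $S\subset\mathrm{IA}$. Both proofs are by induction on $n$, the case $n=1$ being trivial.

### Proof of Theorem A

Some $a,b\in S$ do not commute. Put $\Gamma=\langle a,b\rangle$. By (Q6), $\Gamma$ is not virtually solvable. Let $\mathcal F$ be a maximal proper $\Gamma$-invariant system.

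Suppose that $\Gamma$ has nonabelian image in $\mathrm{Out}(A)$ for some $[A]\in\mathcal F$. By (Q6) and induction, two words of bounded length freely generate a free semigroup in that image. The same words do so in $\Gamma$. We may therefore assume that all these images are abelian.

**Sporadic case.** Here $\Gamma$ fixes the one-edge splitting determined by $\mathcal F$. Fix an edge, and let $A_1,A_2$ be the stabilizers of its endpoints. The lifts fixing this edge define a homomorphism
$$\Gamma\to\mathrm{Aut}(A_1)\times\mathrm{Aut}(A_2).$$
It is injective unless the splitting is a loop with cyclic vertex group. In that exceptional case the lifts have the form $u\mapsto u$, $x\mapsto xu^k$, so $\Gamma$ would be abelian.

We now argue as in [KLN]. The commutator $c=[a,b]$ acts on $A_i$ as conjugation by some $c_i\in A_i$. Suppose that $g(c_i)$ does not commute with $c_i$, for some $i$ and some $g\in\{a,b\}$. Then these two elements of $A_i$ generate a free group of rank 2, and hence so do $c$ and $gcg^{-1}$.

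Otherwise, for each $c_i\ne1$, the group $\Gamma$ preserves the maximal cyclic subgroup containing $c_i$. The normal closure of $c$ is then abelian. So $\Gamma$ is metabelian, a contradiction.

**Nonsporadic case.** By Theorem C with $m=2$, we can apply (Q5) to a ball in $\Gamma$ whose radius is bounded in terms of $n$. This gives the required free semigroup, unless $\Gamma$ preserves a pair of points of $\partial\mathcal{FS}(\mathcal F)$. Suppose that it does.

By (Q2b) and (Q7), some $\phi\in\Gamma$ is loxodromic on $\mathcal{FF}(\mathcal F)$, hence also on $\mathcal{FS}(\mathcal F)$. The invariant pair must be its pair of fixed points. So, for a vertex $x$ and any $g\in\Gamma$, the quasigeodesics $\langle\phi\rangle x$ and $g\langle\phi\rangle x$ are at finite Hausdorff distance in $\mathcal{FS}(\mathcal F)$. The same is then true in $\mathcal{FF}(\mathcal F)$.

Thus $\Gamma$ has a finite orbit in $\partial\mathcal{FF}(\mathcal F)$. By (Q7), $\Gamma$ is virtually abelian, a contradiction. ∎

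### Proof of Theorem B

Suppose that all elements of length at most $N$ grow polynomially, where $N$ is large in terms of $n$. We must show that all elements of $\langle S\rangle$ do.

We first show that $\langle S\rangle$ fixes a splitting. If not, choose a minimal subset $S_0\subset S$ with no common fixed splitting, and put $k=|S_0|$. By (Q1), the fixed sets of its elements are subcomplexes of the sphere complex. If $k\ge2$, then by (Q8) every nonempty proper subfamily of them has contractible intersection. By the nerve theorem, their union is homotopy equivalent to the sphere $S^{k-2}$. Hence $k\le3n-2$.

A maximal proper $\langle S_0\rangle$-invariant system $\mathcal F$ is nonsporadic. By Theorem C with $m=3n-2$, some element of length bounded in terms of $n$ is loxodromic on $\mathcal{FS}(\mathcal F)$. For $N$ large this element grows polynomially. But then, by (Q2a), it preserves a sporadic system containing $\mathcal F$, and so fixes a vertex of $\mathcal{FS}(\mathcal F)$. This is a contradiction.

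So $\langle S\rangle$ fixes a splitting. By induction, all its elements grow polynomially on the vertex groups. An element fixing a splitting grows polynomially relative to the vertex groups, so they carry all its attracting laminations [HM1]. Hence no element of $\langle S\rangle$ has an attracting lamination, and all of them grow polynomially. ∎
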